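\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[text={425pt,650pt},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\bf{Remark}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\newcommand{\del}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Growth of spheres]
{Growth of spheres in groups of polynomial growth: the optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an infinite finitely generated group of polynomial growth of degree $Q$, and let $S(n)$ be the sphere of radius $n$ in a word metric. It is conjectured that $\#S(n)$ has order $n^{Q-1}$. For nilpotent groups of class $s\geq3$, the known upper bound was $O(n^{Q-1/s})$.

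We show that the conjectured exponent is correct for every group and every finite generating set:

\noindent (i) for each $\ep>0$,
\[
c\,n^{Q-1}\leq \#S(n)\leq C_\ep\, n^{Q-1+\ep};
\]

\noindent (ii) if $\Gamma$ is nilpotent of class $s$, then $n^\ep$ can be replaced by $\exp(C(\log\log n)^{s+1})$.

The bound in (i) extends to fronts issued from arbitrary closed sets in periodic geodesic spaces, including Riemannian coverings. The proof views a sphere as a level set of a solution to an eikonal equation, and constructs approximate backward characteristics that begin with a straight segment.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be an infinite group with a finite symmetric generating set. Denote by $B(n)$ and $S(n)$ the sets of elements of word length at most $n$ and exactly $n$, respectively. Suppose that $\Gamma$ has polynomial growth. Then $\Gamma$ is virtually nilpotent \cite{Gr}, and Pansu \cite{Pa} proved that $n^{-Q}\#B(n)$ tends to a constant $c_\Gamma>0$ for some integer $Q\geq1$. His result is a homogenization theorem. The word length solves a periodic shortest path problem, and after rescaling it converges to a sub-Finsler distance on a Carnot group.

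Breuillard and Le Donne \cite{BL} conjectured that, for nilpotent $\Gamma$,
\begin{equation}\label{conj-ball}
\#B(n)=c_\Gamma n^Q+O(n^{Q-1}).
\end{equation}
For spheres this predicts
\begin{equation}\label{conj-sphere}
\#S(n)=O(n^{Q-1}).
\end{equation}
The estimate \eqref{conj-sphere} clearly holds on average in $n$, so the question is whether individual spheres can be much larger. The purpose of this paper is to determine the exponent.

Both statements are known for abelian groups (see \cite{Bu}), and for nilpotent groups of class $2$ by a theorem of Stoll \cite{St}. In general, the doubling property gives $\#S(n)=O(n^{Q-\beta})$ for some small $\beta>0$, as shown by Colding and Minicozzi \cite{CM} and Tessera \cite{Te}. In class $s\geq 3$, the value $\beta=2/(3s)$ was obtained in \cite{BL}. Gianella \cite{Gi} improved it to $\beta=1/s$, and Bodart \cite{Bo} extended this to virtually nilpotent groups. We know of no better general bound. Note that these exponents tend to $0$ as $s$ grows.

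The proofs in \cite{BL,Gi,Bo} compare the word length with a continuous distance, and so trap $S(n)$ in an annulus. Two difficulties stand in the way of reaching $\beta=1$.
\begin{itemize}
\item[(1)] The annulus can be thick. The error in Pansu's theorem may be of order $\sqrt n$ already in class $2$ \cite{BL}, and the bounded distance comparison used by Stoll fails in class $3$ \cite{Bo}.
\item[(2)] Geodesics give little direct information on the shape of a sphere. In a free nilpotent group every positive word is geodesic, so the direction of a geodesic may change at every scale.
\end{itemize}

Our argument resembles an idea of Mitake, Tran and Yu \cite[Lemma 2.1 and Remark 3]{MTY} from the homogenization of convex Hamilton-Jacobi equations on $\R^n$. They control the solution at a point through the deviation of one backward characteristic from a straight line. They also observe that the characteristic may be replaced by any curve with nearly the same action, which can be built by cutting and joining. (In that setting the optimal rate was later obtained in \cite{TY}.) We work with backward characteristics near the endpoint of a geodesic, at all scales. The freedom to modify the characteristic overcomes (2). An approximate characteristic that starts along a straight line places a cone behind the sphere, and these cones allow us to count points without knowing where the sphere is. This avoids (1).

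\subsection{Main results}
Balls are closed, and $\cN(E,r)$ is the least number of balls of radius $r$ needed to cover $E$. For $\Lambda>0$, we write
\[
\ell(\Lambda)=\log\log(\Lambda+16)\geq1.
\]

\subsubsection*{Word metrics}

\begin{thm}\label{thm:word}
Let $\Gamma$ be an infinite group of polynomial growth of degree $Q$, with any finite symmetric generating set.

{\rm (i)} There is $c>0$ and, for each $\ep>0$, there is $C_\ep>0$ such that
\begin{equation}\label{main-word}
c\,n^{Q-1}\leq\#S(n)\leq C_\ep\,n^{Q-1+\ep}\qquad\text{for all } n\geq1.
\end{equation}
In particular, $\log\#S(n)/\log n\to Q-1$. Moreover, for every finite set $A\subset\Gamma$,
\begin{equation}\label{main-set}
\#\big(AB(n)\setminus AB(n-1)\big)\leq C_\ep\,n^{-1+\ep}\,\#\big(AB(n)\big).
\end{equation}

{\rm (ii)} If $\Gamma$ is nilpotent of class $s$, then
\begin{equation}\label{main-nil}
\#S(n)\leq n^{Q-1}\exp\big(C\ell(n)^{s+1}\big)\qquad\text{for all } n\geq1.
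\end{equation}
The constants depend on $\Gamma$ and the generating set, but not on $n$ or $A$.
\end{thm}

\begin{rem}
Theorem \ref{thm:word} settles the value of the exponent: every $\beta<1$ is admissible, whatever the class, and no $\beta>1$ is. It falls short of \eqref{conj-sphere} by a subpolynomial factor, which we have not been able to remove. We prove nothing new about the error term in \eqref{conj-ball}.
\end{rem}

\subsubsection*{Periodic spaces}
Consider a metric space $(X,\rho)$ satisfying
\begin{itemize}
\item[(H)] $X$ is proper and geodesic, and a finitely generated group of polynomial growth of degree $Q\geq1$ acts on it properly and cocompactly by isometries.
\end{itemize}
For a nonempty closed set $A\subset X$, the front issued from $A$ at time $R$ is
\[
\Sigma_R(A)=\{a\in X\,:\,\rho(a,A)=R\}.
\]

\begin{thm}\label{thm:periodic}
Assume {\rm (H)}. For each $\ep>0$, there is $C_\ep>0$ such that
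\begin{equation}\label{main-periodic}
\cN\big(\Sigma_R(A)\cap B(o,r),1\big)\leq C_\ep\,r^{Q-1+\ep}
\end{equation}
for all nonempty closed $A\subset X$, all $o\in X$ and all $1\leq r\leq R$. If $X$ is a Cayley graph of a nilpotent group of class $s$, the right hand side can be replaced by $r^{Q-1}\exp(C\ell(r)^{s+1})$.
\end{thm}

For example, let $X$ be the universal cover of a closed Riemannian manifold whose fundamental group has growth degree $Q\geq 1$. Each point of $B(o,R+1)\setminus B(o,R)$ is within distance $1$ of $\Sigma_R(\{o\})$, so this annulus has volume $O(R^{Q-1+\ep})$.

\subsubsection*{Carnot groups}
Both theorems come from an estimate in the homogenized space. Let $(G,d)$ be a sub-Finsler Carnot group; the definitions are recalled in Section \ref{sec:char}.

\begin{defn}\label{def:front}
Let $\del\geq0$. A set $E\subset G$ is a $\del$-front if, for every $a\in E$, there is a $1$-Lipschitz curve $\gam:[0,1]\to G$ with
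\[
\gam(0)=a,\qquad \dist(\gam(1),E)\geq1-\del.
\]
We call $\gam$ an approximate backward characteristic at $a$.
\end{defn}

The model case is $E=\{\dist(\cdot,A)=R\}$ with $A$ closed and $R\geq1$. This is a $0$-front, and $\gam$ runs back toward $A$ along a shortest path.

\begin{thm}\label{thm:carnot}
Let $G$ have step at most $s$ and homogeneous dimension $Q\geq1$. There is $C>0$, depending only on $(G,d)$ and $s$, such that
\[
\cN\big(E\cap B(o,1),\del\big)\leq\del^{1-Q}\exp\big(C\ell(1/\del)^s\big)
\]
for every $\del\in(0,1]$, every $\del$-front $E$ and every $o\in G$.
\end{thm}

No smoothness or strict convexity of the norm is assumed, and abnormal geodesics are allowed.

\begin{rem}
Several tools are borrowed. The correction of an error in the top layer by short detours (Lemma \ref{lem:correct}) goes back to Leonardi and Monti \cite{LM}. Its combination with an induction on the step is due to Hakavuori and Le Donne \cite{HL1,HL2}; see also \cite{MPV}. Those papers use it to exclude corners and to study tangents of geodesics. Lemma \ref{lem:cone} is a finite scale version of the measure estimate for intrinsic Lipschitz graphs \cite{FS}, and sorting points by their good and bad scales is a device of Cheeger and Naber \cite{CN}. The main new ingredient is Proposition \ref{prop:straight}. It applies to every Lipschitz curve, and says that over $N$ dyadic scales the direction of straightening has to be changed only $O((\log N)^{s-1})$ times.
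\end{rem}

\subsection*{Organization of the paper}
Section \ref{sec:char} fixes the notation and constructs the straightened characteristics. Theorem \ref{thm:carnot} is proved in Section \ref{sec:carnot}. In Section \ref{sec:periodic}, we return to periodic spaces and deduce Theorems \ref{thm:periodic} and \ref{thm:word}. The Appendix (Section \ref{appen}) contains a standard estimate on lifts and the convergence theorems that we quote.

\section{Settings and Straightening of Backward Characteristics}\label{sec:char}

\subsection{Settings and simplifications}
A Carnot group of step at most $s$ is a simply connected Lie group $G$ with Lie algebra $V_1\oplus\dots\oplus V_s$, where $[V_1,V_j]=V_{j+1}$ and $V_{s+1}=0$. Fix a norm $\|\cdot\|$ on $V_1$. The \emph{lift} of a Lipschitz path $x:[0,T]\to V_1$ with $x(0)=0$ is the curve $\xi$ in $G$ which starts at the identity $e$ and has left logarithmic derivative $\dot x$. The distance $d(g,h)$ is the least length of a path whose lift ends at $g^{-1}h$. We abbreviate $d(g)=d(e,g)$.

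The distance $d$ is left invariant, proper and geodesic. The $1$-Lipschitz curves starting at $e$ are exactly the lifts of $1$-Lipschitz paths. The automorphism acting by $\lam^j$ on $V_j$ multiplies $d$ by $\lam$, and we use it whenever we rescale. The Haar measure is both left and right invariant. We normalize it so that balls of radius $r$ have measure $r^Q$, where $Q=\sum_jj\dim V_j$. In particular, $G$ is doubling.

For a finite dimensional normed space $V$, let $F_s(V)$ be the free Carnot group of step $s$ with first layer $V$. We use three natural homomorphisms:
\[
F_s(V_1)\to G,\qquad F_s(V)\to F_{s-1}(V),\qquad F_s(U)\hookrightarrow F_s(V),
\]
where $U\subset V$ is a subspace with the induced norm. Each of them sends lifts to lifts and is $1$-Lipschitz. The kernel of the second one is the central subgroup $\exp V_s$.

In the rest of this section, we work in $F_s(V)$ with $\dim V\leq m$. By John's theorem, there is a Euclidean norm on $V$ with $|v|\leq\|v\|\leq\sqrt m\,|v|$. It induces a Euclidean norm on each layer $V_j\subset V^{\otimes j}$. The letter $C$ stands for constants that depend only on $m$ and $s$. We have
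\begin{equation}\label{box}
C^{-1}|Z|^{1/j}\leq d(\exp Z)\leq C|Z|^{1/j}\qquad\text{for } Z\in V_j.
\end{equation}
Also, if $x,x':[0,\tau]\to V$ are $1$-Lipschitz paths from $0$ with lifts $\xi,\xi'$, then
\begin{equation}\label{stab}
\sup_{[0,\tau]}\|x-x'\|\leq\kappa\tau\quad\Longrightarrow\quad d(\xi(\tau),\xi'(\tau))\leq C\tau\kappa^{1/s}.
\end{equation}
See the Appendix for these two facts.

\subsection{Straight intervals}

\begin{defn}\label{def:straight}
Let $\xi$ be a $1$-Lipschitz curve on $[0,T]$ in a Carnot group, with $\xi(0)=e$, and let $\eta\in(0,1)$. A closed interval $I\subset(0,T]$ is $\eta$-straight for $\xi$ if there is $v\in V_1$ with $\|v\|\leq1$ such that
\[
d(\exp(rv),\xi(T))\leq T-(1-\eta)r\qquad\text{for all } r\in I.
\]
An interval $[a,b]$ is short if $b\leq2a$.
\end{defn}

Thus $\xi$ can be replaced by a curve with the same endpoints which follows $t\mapsto\exp(tv)$ up to time $r$ and has length at most $T+\eta r$. It is essential that one vector $v$ serves for the whole of $I$.

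\begin{prop}\label{prop:straight}
For $m,s\geq1$ and $\eta\in(0,1)$, there is $K=K(m,s,\eta)$ with the following property. Let $\dim V\leq m$, let $\xi:[0,T]\to F_s(V)$ be $1$-Lipschitz with $\xi(0)=e$, and let $\Lambda\geq1$. Then $[T/\Lambda,T]$ is the union of at most $K\ell(\Lambda)^{s-1}$ closed intervals, each of which is short or $\eta$-straight for $\xi$.
\end{prop}

We prepare the inductive step in three lemmas. Assume that $s\geq2$ and $T=1$, and let $\xi$ be the lift of $x:[0,1]\to V$.

Define the successive widths of $x$ as follows. Put $U_0=\{0\}$ and $w_0=1$. Given $U_{i-1}$, let $w_i$ be the largest Euclidean distance from $U_{i-1}$ to a point of $x$, attained at $x(t_i)$. If $w_i>0$, put $U_i=U_{i-1}+\R x(t_i)$ and continue. We obtain
\[
1=w_0\geq w_1\geq\dots\geq w_k>w_{k+1}=0,\qquad k\leq m.
\]
At a scale $\tau$ well inside $(w_{i+1},w_i)$, two things happen. The initial part $x|_{[0,\tau]}$ almost lies in $U_i$, while the remaining part travels much farther than $\tau$ in all directions of $U_i$. The first two lemmas make use of these facts in turn.

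\begin{lem}\label{lem:project}
Let $0\leq i\leq k$ and $w_{i+1}\leq\tau\leq1$, $\tau>0$. There is a $1$-Lipschitz path $x':[0,\tau]\to U_i$ from $0$ whose lift $\xi'$ satisfies
\[
d(\xi(\tau),\xi'(\tau))\leq C\tau\,(w_{i+1}/\tau)^{1/(2s)}.
\]
\end{lem}

\begin{proof}
Write $w=w_{i+1}$. If $w=0$, take $x'=x$. Otherwise, divide $[0,\tau]$ into $\lceil\sqrt{\tau/w}\rceil$ intervals of equal length $h$, so that $\frac12\sqrt{w\tau}\leq h\leq\sqrt{w\tau}$. Project the points $x(jh)$ orthogonally to $U_i$, and interpolate linearly. Each point moves by at most $\sqrt m\,w$ in the norm $\|\cdot\|$. Hence the resulting path has Lipschitz constant at most $1+2\sqrt m\,w/h$. Divide it by this number to get $x'$. Then
\[
\sup_{[0,\tau]}\|x-x'\|\leq C\Big(h+w+\frac{\tau w}{h}\Big)\leq C\sqrt{w\tau},
\]
and \eqref{stab} gives the conclusion.
\end{proof}

\begin{lem}\label{lem:correct}
Let $0\leq i\leq k$ and $0<\tau\leq w_i$. Let $z$ belong to the kernel of $F_s(U_i)\to F_{s-1}(U_i)$, and suppose that its distance from $e$ in $F_s(U_i)$ is at most $3\tau$. Then
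\[
d(z\xi(\tau),\xi(1))\leq1-\tau+C\tau\,(\tau/w_i)^{1/s}.
\]
\end{lem}

\begin{proof}
If $i=0$, then $z=e$ and the claim is clear. Let $i\geq1$, and let $e_1,\dots,e_i$ be the orthonormal basis of $U_i$ obtained from $x(t_1),\dots,x(t_i)$ by the Gram--Schmidt process. The matrix
\[
a_{pl}=\langle x(t_l),e_p\rangle,\qquad 1\leq p,l\leq i,
\]
is upper triangular, with $a_{pp}=w_p$. Since $e_p\perp U_{p-1}$, we also have $|a_{pl}|\leq w_p$. So this matrix is the product of $\operatorname{diag}(w_1,\dots,w_i)$ and a unipotent triangular matrix with entries in $[-1,1]$. The entries of its inverse are therefore at most $C/w_i$ in absolute value.

Arrange $t_1,\dots,t_i$ in increasing order as $\sigma_1<\dots<\sigma_i$. As $t_l\geq|x(t_l)|\geq w_i$, we have $\sigma_1\geq\tau$. By the previous paragraph, each $e_p$ is a linear combination of
\[
x(\sigma_1),\quad x(\sigma_2)-x(\sigma_1),\quad\dots,\quad x(\sigma_i)-x(\sigma_{i-1})
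\]
with coefficients bounded by $C/w_i$.

Write $z=\exp Z$. By \eqref{box} in $F_s(U_i)$, $|Z|\leq C\tau^s$. The linear map $(Y_p)\mapsto\sum_p[e_p,Y_p]$ sends $i$-tuples in the layer $s-1$ of $F_s(U_i)$ onto its layer $s$. In the basis $(e_p)$, this map depends only on $i$ and $s$. Hence $Z$ has a preimage of size at most $C\tau^s$. We substitute the above expressions for the $e_p$, put $\sigma_0=\tau$, and obtain $Y_1,\dots,Y_i\in V_{s-1}$ such that
\begin{equation}\label{split}
Z=\sum_{l=1}^i[x(\sigma_l)-x(\sigma_{l-1}),Y_l]+Z',\qquad Z'=[x(\tau),Y_1],\qquad |Y_l|\leq\frac{C\tau^s}{w_i}.
\end{equation}
Set $y_l=\exp Y_l$. Since $|x(\tau)|\leq\tau\leq w_i$, \eqref{box} yields
\begin{equation}\label{cheap}
d(y_l)\leq C\tau\Big(\frac\tau{w_i}\Big)^{\frac1{s-1}}\leq C\tau\Big(\frac\tau{w_i}\Big)^{\frac1s},\qquad d(\exp Z')\leq C\tau\Big(\frac\tau{w_i}\Big)^{\frac1s}.
\end{equation}

We now insert the detours $y_l$ and $y_l^{-1}$ at the two ends of $\xi|_{[\sigma_{l-1},\sigma_l]}$. Let $g_l=\xi(\sigma_l)$. For $Y\in V_{s-1}$, we have
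\[
g_l\exp(Y)g_l^{-1}=\exp(Y)\exp[x(\sigma_l),Y],
\]
and the last factor is central. Therefore
\[
c_l:=(g_{l-1}y_lg_{l-1}^{-1})(g_ly_l^{-1}g_l^{-1})=\exp\big(-[x(\sigma_l)-x(\sigma_{l-1}),Y_l]\big),
\]
and $zc_1\cdots c_i=\exp Z'$ by \eqref{split}. On the other hand,
\[
d(g_{l-1},c_lg_l)=d(y_l\,g_{l-1}^{-1}g_l\,y_l^{-1})\leq\sigma_l-\sigma_{l-1}+2d(y_l).
\]
Apply the triangle inequality and left invariance along the chain
\[
zg_0,\quad zc_1g_1,\quad\dots,\quad zc_1\cdots c_ig_i=g_i\exp Z',\quad g_i,\quad\xi(1).
\]
This gives
\[
d(z\xi(\tau),\xi(1))\leq1-\tau+2\sum_{l=1}^id(y_l)+d(\exp Z'),
\]
and we conclude by \eqref{cheap}.
\end{proof}

Together, the two lemmas lower the step by one on a whole range of scales.

\begin{lem}\label{lem:window}
There is $D_0=D_0(m,s,\eta)\geq1$ such that the following holds. Suppose that $D\geq D_0$, $0\leq i\leq k$, $\tau>0$, and
\begin{equation}\label{window}
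w_{i+1}\leq \exp(-D)\,\tau,\qquad\tau\leq \exp(-D)\,w_i,\qquad1\leq\lam\leq \exp(D/(4s)).
\end{equation}
Let $x'$ be given by Lemma \ref{lem:project}, and let $\zeta$ be its lift to $F_{s-1}(U_i)$. Then every interval $I\subset[\tau/\lam,\tau]$ that is $\frac\eta2$-straight for $\zeta$ is $\eta$-straight for $\xi$.
\end{lem}

\begin{proof}
Let $v\in U_i$ be the vector associated with $I$, and let $r\in I$. In $F_{s-1}(U_i)$, there is a curve from $\exp(rv)$ to $\zeta(\tau)$ of length at most $\tau-(1-\frac\eta2)r$. Lift it to a curve of the same length in $F_s(U_i)$ starting at $\exp(rv)$. This curve ends at $z\xi'(\tau)$ for some $z$ in the kernel of $F_s(U_i)\to F_{s-1}(U_i)$. Consecutive points of the chain $e$, $\exp(rv)$, $z\xi'(\tau)$, $z$ are at distance at most $\tau$ in $F_s(U_i)$. Thus Lemma \ref{lem:correct} applies to $z$. In $F_s(V)$, we get
\begin{align*}
d(\exp(rv),\xi(1))&\leq\tau-\Big(1-\frac\eta2\Big)r+d(z\xi'(\tau),z\xi(\tau))+d(z\xi(\tau),\xi(1))\\
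&\leq1-\Big(1-\frac\eta2\Big)r+C\tau \exp(-D/(2s)).
\end{align*}
As $\tau\leq\lam r$, the last term is at most $Cr\exp(-D/(4s))$. This is at most $\eta r/2$ once $D_0$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:straight}]
We argue by induction on $s$, for all $V$ and $\eta$ at once. By rescaling, we may take $T=1$. If $s=1$, then $F_1(V)=V$ and $v=x(1)$ satisfies $\|x(1)-rv\|\leq1-r$ for $0<r\leq1$. So $[1/\Lambda,1]$ itself is $\eta$-straight.

Let $s\geq2$. We pass to the variable $\log r\in[-L,0]$, where $L=\log\Lambda$. Put
\[
P=\{\log w_0,\dots,\log w_k\}.
\]
This set has at most $m+1$ points and contains $0$. The scales $r$ with $\dist(\log r,P)\leq D_0$ are covered by at most $CD_0$ short intervals.

Next, let $D=2^jD_0\leq L$ with $j\geq0$ an integer. The set
\[
\{\theta\in[-L,0]\,:\,D\leq\dist(\theta,P)\leq2D\}
\]
is a union of at most $2(m+1)$ closed intervals of length at most $D$, at most one on each side of each point of $P$. Cut each of them into $4s$ equal pieces. In the variable $r$, every piece has the form $[\tau/\lam,\tau]$, with $\lam\leq\Lambda$, and satisfies \eqref{window} for some $i$. By the induction hypothesis for $\zeta$ and Lemma \ref{lem:window}, it is the union of at most $K(m,s-1,\eta/2)\,\ell(\Lambda)^{s-2}$ intervals that are short or $\eta$-straight for $\xi$.

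Every point of $[-L,0]$ is within distance $L$ of $P$, so all scales have been covered. There are at most $C\ell(\Lambda)$ values of $D$, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:carnot}}\label{sec:carnot}

In this section, $G$ is the group of Theorem \ref{thm:carnot}, and constants depend only on $(G,d)$ and $s$. Since $F_s(V_1)\to G$ is $1$-Lipschitz and sends lifts to lifts, Proposition \ref{prop:straight} also holds for curves in $G$.

We need a rough bound on conjugation: there is $C_0$ such that
\begin{equation}\label{conj}
d(g^{-1}yg)\leq\tfrac14d(g)+C_0\,d(y)\qquad\text{for all } g,y\in G.
\end{equation}
Indeed, by compactness, there is $\kappa>0$ such that $d(g^{-1}yg)\leq\frac14$ whenever $d(g)=1$ and $d(y)\leq\kappa$. After rescaling, this covers the case $d(y)\leq\kappa d(g)$. In the opposite case, the triangle inequality gives $d(g^{-1}yg)\leq(1+2/\kappa)d(y)$.

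The following lemma converts a cone condition into a gain of one dimension.

\begin{lem}\label{lem:cone}
Let $0<h\leq r$, and let $v\in V_1$ with $\|v\|\leq1$. Suppose that $F\subset B(o,r)$ satisfies
\begin{equation}\label{cone}
d(a\exp(tv),a')\geq\frac t2-h\qquad\text{for all } a,a'\in F,\ t\in[h,r].
\end{equation}
Then $\cN(F,h)\leq C(r/h)^{Q-1}$.
\end{lem}

\begin{proof}
Let $F_0$ be a maximal subset of $F$ with mutual distances greater than $h$, so that $\cN(F,h)\leq\#F_0$. Put $M=4(C_0+3)$. We claim that the sets
\begin{equation}\label{tubes}
B(a,h/2)\exp(jMhv),\qquad a\in F_0,\quad j\in\Z\cap\big[0,r/(Mh)\big],
\end{equation}
are pairwise disjoint. This is clear for two sets with the same $j$. If two sets with different $j$ meet, then
\[
a'y'=ay\exp(tv)=a\exp(tv)\cdot\exp(-tv)\,y\exp(tv)
\]
for some $a,a'\in F_0$, $y,y'\in B(e,h/2)$ and $t\in[Mh,r]$. By \eqref{cone} and \eqref{conj},
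\[
\frac t2-h\leq d(a\exp(tv),a')\leq\frac t4+C_0h+h.
\]
Hence $t\leq4(C_0+2)h<Mh$, a contradiction.

The Haar measure is right invariant, so each set in \eqref{tubes} has measure $(h/2)^Q$. All of them lie in $B(o,3r)$, and $j$ takes at least $r/(Mh)$ values. Therefore $\#F_0\leq6^QM(r/h)^{Q-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:carnot}]
A $\del$-front is also a $\del'$-front for $\del'\geq\del$, and $G$ is doubling. We may thus assume that $\del=2^{-N}$ for an integer $N\geq0$.

Fix a finite subset $\cV$ of the unit ball of $V_1$ such that, for each $v'$ in this ball, some $v\in\cV$ satisfies $d(\exp v,\exp v')\leq\frac14$. By rescaling,
\begin{equation}\label{net}
d(\exp(tv),\exp(tv'))\leq t/4\qquad\text{for all } t\geq0.
\end{equation}

\noindent{\bf Step 1. Cones.}
Let $a\in E$, and let $\gam$ be an approximate backward characteristic at $a$. Apply Proposition \ref{prop:straight} to $\xi=a^{-1}\gam$ with $\eta=\frac14$. It writes $[\del,1]$ as a union of at most
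\[
J=\lceil K\ell(1/\del)^{s-1}\rceil
\]
closed intervals, each short or $\frac14$-straight. Let $I$ be a straight one, with vector $v'$. For $t\in I$,
\begin{align*}
\dist(a\exp(tv'),E)&\geq\dist(\gam(1),E)-d(\exp(tv'),\xi(1))\\
&\geq(1-\del)-\Big(1-\frac34t\Big)=\frac34t-\del.
\end{align*}
In view of \eqref{net}, there is $v\in\cV$ with
\begin{equation}\label{cone-a}
\dist(a\exp(tv),E)\geq\frac t2-\del\qquad\text{for all } t\in I.
\end{equation}

\noindent{\bf Step 2. Types.}
Round each endpoint of these intervals both up and down to an integer power of $2$, and list the resulting numbers as
\[
1=r_0>r_1>\dots>r_q=\del,\qquad q\leq4J.
\]
If $r_{j-1}>2r_j$, then no endpoint lies in $(r_j,r_{j-1})$. In that case $[r_j,r_{j-1}]$ is contained in one of the intervals, which is not short and is therefore straight. Let $v_j\in\cV$ be its vector in \eqref{cone-a}. If $r_{j-1}=2r_j$, choose $v_j\in\cV$ arbitrarily. We call the list $(r_j,v_j)_{1\leq j\leq q}$ the type of $a$. The number of possible types is at most
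\begin{equation}\label{types}
\big(2(N+1)\#\cV\big)^{4J+1}\leq\exp\big(C\ell(1/\del)^s\big).
\end{equation}

\noindent{\bf Step 3. Counting.}
Let $E'$ be the set of points of $E\cap B(o,1)$ of a given type. For every ball $B$ of radius $r_{j-1}$,
\[
\cN(E'\cap B,r_j)\leq C(r_{j-1}/r_j)^{Q-1}.
\]
When $r_{j-1}=2r_j$, this is the doubling property. Otherwise it follows from Lemma \ref{lem:cone} with $v=v_j$ and $h=r_j\geq\del$, because \eqref{cone-a} implies \eqref{cone}. Multiplying over $j$, we find
\[
\cN(E',\del)\leq C^{4J}\del^{1-Q}.
\]
Summing over the types and using \eqref{types} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:periodic} and \ref{thm:word}}\label{sec:periodic}

Assume (H), and let $(G,d)$ be the limit of $X$ given by Theorem \ref{thm:pansu}, of step at most $s$. Let $\omega(r)$ be the infimum of all $\del>0$ such that, for every $o\in X$, there is a map $\phi:B(o,3r)\to G$ with
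\begin{equation}\label{chart}
\Big|d(\phi(a),\phi(b))-\frac{\rho(a,b)}r\Big|\leq\del\qquad\text{for all } a,b\in B(o,3r).
\end{equation}
For large $r$, the group moves any ball of radius $3r$ into the ball of radius $4r$ about a fixed point. Thus Theorem \ref{thm:pansu} gives $\omega(r)\to0$ as $r\to\infty$. For Cayley graphs of nilpotent groups, Theorem \ref{thm:BL} gives $\omega(r)\leq Cr^{-\alpha}$ for large $r$.

We also note that, for fixed $M$ and all $r\geq\frac12$, a ball of radius $Mr$ in $X$ is covered by a bounded number of balls of radius $r$. This follows from (H), since balls of large radius $r$ contain a number of orbit points comparable to $r^Q$.

The point of the next lemma is that $X$ is compared with $G$ only inside a ball of radius $r$, however large $R$ may be.

\begin{lem}\label{lem:transfer}
Suppose that $R\geq2r$ and $\omega(r)<\del\leq\frac12$. Then, for all nonempty closed $A\subset X$ and all $o\in X$,
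\[
\cN\big(\Sigma_R(A)\cap B(o,r),5\del r\big)\leq\del^{1-Q}\exp\big(C_1\ell(1/\del)^s\big),
\]
where $C_1$ depends only on $(G,d)$ and $s$.
\end{lem}

\begin{proof}
Write $\Sigma=\Sigma_R(A)\cap B(o,r)$. Take $\phi$ as in \eqref{chart}, and put $E=\phi(\Sigma)$. For $a\in\Sigma$, let $b$ be the point at distance $2r$ from $a$ on a shortest path from $a$ to $A$. Then $b\in B(o,3r)$ and $\rho(b,A)=R-2r$. Hence $\rho(b,a')\geq2r$ for all $a'\in\Sigma$. By \eqref{chart},
\[
2-\del\leq\dist(\phi(b),E)\leq d(\phi(a),\phi(b))\leq2+\del.
\]
If $\gam$ is a unit speed geodesic from $\phi(a)$ to $\phi(b)$, then
\[
\dist(\gam(1),E)\geq(2-\del)-(1+\del)=1-2\del.
\]
So $E$ is a $2\del$-front. It lies in $B(\phi(o),2)$, which is covered by a bounded number of unit balls. By Theorem \ref{thm:carnot}, $E$ is covered by at most $\del^{1-Q}\exp(C_1\ell(1/\del)^s)$ balls of radius $2\del$. The preimage under $\phi$ of each of them has diameter at most $5\del r$.
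\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
After covering $B(o,r)$ by a bounded number of balls of radius $r_0=r/2$, it suffices to estimate the part of $\Sigma_R(A)$ in one of them. Note that $R\geq2r_0$.

\smallskip
\noindent{\bf Case 1. General $X$.}
Given $\ep>0$, fix $\del\in(0,\frac1{10})$ so small that
\[
\del^{1-Q}\exp\big(C_1\ell(1/\del)^s\big)\leq(5\del)^{1-Q-\ep}.
\]
Then fix $r_*\geq1/\del$ such that $\omega<\del$ on $[r_*,\infty)$. Let $r_j=(5\del)^jr_0$, and let $q\geq0$ be the first index with $r_q<r_*$. For $j<q$, Lemma \ref{lem:transfer} covers the part of $\Sigma_R(A)$ in any ball of radius $r_j$ by at most $(r_j/r_{j+1})^{Q-1+\ep}$ balls of radius $r_{j+1}$. We end up with at most
\[
(r_0/r_q)^{Q-1+\ep}\leq r^{Q-1+\ep}
\]
balls of radius $r_q$; here we used $r_q\geq\frac12$. As $r_q<r_*$, each of them is covered by a bounded number of unit balls. This proves \eqref{main-periodic}.

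\smallskip
\noindent{\bf Case 2. $X$ is a Cayley graph of a nilpotent group of class $s$.}
Let $\beta=\alpha/2\in(0,1)$. Fix $r_*\geq16$ such that $\omega(t)<\frac15t^{-\beta}$ for $t\geq r_*$. This time put $r_{j+1}=r_j^{1-\beta}$, and let $q$ again be the first index with $r_q<r_*$. Then $q\leq C\ell(r)$ and $r_q\geq\frac12$. For $j<q$, use Lemma \ref{lem:transfer} at the scale $r_j$ with $\del=\frac15r_j^{-\beta}$. In passing from radius $r_j$ to radius $r_{j+1}$, the number of balls is multiplied by at most
\[
(r_j/r_{j+1})^{Q-1}\exp\big(C\ell(r)^s\big).
\]
The product over $j<q$ is at most $r^{Q-1}\exp(C\ell(r)^{s+1})$, and we finish as in Case 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:word}]
The Cayley graph of $\Gamma$, with edges of length $1$, satisfies (H), and each unit ball in it contains a bounded number of vertices. Since $S(n)\subset\Sigma_n(\{e\})$, Theorem \ref{thm:periodic} with $o=e$ and $r=R=n$ gives \eqref{main-nil} and the upper bound in \eqref{main-word}.

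For \eqref{main-set}, let $A_0$ be a maximal subset of $A$ with mutual distances greater than $n$. The balls of radius $n/2$ about the points of $A_0$ are disjoint, so
\[
\#(AB(n))\geq c\,n^Q\,\#A_0.
\]
The set $AB(n)\setminus AB(n-1)$ lies in $\Sigma_n(A)$ and within distance $2n$ of $A_0$. It is thus covered by $C\#A_0$ balls of radius $n$. By Theorem \ref{thm:periodic}, it has at most $C_\ep n^{Q-1+\ep}\#A_0$ elements, and \eqref{main-set} follows.

The lower bound in \eqref{main-word} is known (see \cite{BL}), and we recall the argument. Take a geodesic word of length $2n+1$, with prefixes $g_0=e,g_1,\dots,g_{2n+1}$. For $a\in B(n)$, the path $(ag_j)_j$ starts in $B(n)$ and ends outside it. Hence $ag_j\in S(n)$ for some $j\leq2n$. This shows that $\#B(n)\leq(2n+1)\#S(n)$.
\end{proof}

\section{Appendix}\label{appen}

\subsection{Lifts to free Carnot groups}
We refer to \cite[Chapter 7]{FV} for the following description. The group $F_s(V)$ is a multiplicative subgroup of the truncated tensor algebra $\bigoplus_{j=0}^sV^{\otimes j}$. The lift of $x$ is $\xi=(\xi_0,\dots,\xi_s)$, where
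\[
\xi_0=1,\qquad\xi_j(t)=\int_0^t\xi_{j-1}\otimes dx.
\]
Furthermore, for $g=(1,g_1,\dots,g_s)\in F_s(V)$,
\begin{equation}\label{equiv}
C^{-1}\max_{1\leq j\leq s}|g_j|^{1/j}\leq d(g)\leq C\max_{1\leq j\leq s}|g_j|^{1/j}.
\end{equation}
For the Euclidean norm, this is the equivalence of homogeneous norms on one of finitely many fixed groups. Passing to $\|\cdot\|$ changes $d$ by a factor of at most $\sqrt m$. So $C$ depends only on $m$ and $s$. The estimate \eqref{box} follows at once from \eqref{equiv}.

To check \eqref{stab}, rescale so that $\tau=1$. We may assume that $\kappa\leq1$, since $d(\xi(1),\xi'(1))\leq2$. Integration by parts gives
\begin{align*}
\xi_j(t)-\xi_j'(t)={}&\int_0^t(\xi_{j-1}-\xi'_{j-1})\otimes dx+\xi'_{j-1}(t)\otimes(x-x')(t)\\
&-\int_0^td\xi'_{j-1}\otimes(x-x').
\end{align*}
The functions $\xi'_{j-1}$ are bounded and Lipschitz, with constants at most $1$. By induction, $|\xi_j-\xi'_j|\leq C\kappa$ on $[0,1]$ for all $j$. Hence all components of
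\[
\xi(1)^{-1}\xi'(1)-1=\xi(1)^{-1}\big(\xi'(1)-\xi(1)\big)
\]
are bounded by $C\kappa$, and \eqref{equiv} yields \eqref{stab}.

\subsection{Convergence to the asymptotic cone}
The first result is due to Pansu \cite{Pa}. See also \cite{Br}, where general periodic metrics are treated.

\begin{thm}\label{thm:pansu}
Assume {\rm (H)}, and fix $o\in X$. As $r\to\infty$, $(X,\rho/r,o)$ converges in the pointed Gromov--Hausdorff sense to a sub-Finsler Carnot group $(G,d,e)$ of homogeneous dimension $Q$. If the acting group is nilpotent of class $s$, then $G$ has step at most $s$.
\end{thm}

The second one is the main theorem of \cite{BL}. The value of $\alpha$ plays no role for us.

\begin{thm}\label{thm:BL}
Let $\rho$ be a word metric on a finitely generated nilpotent group. There are $\alpha\in(0,1]$ and $C>0$ such that the Gromov--Hausdorff distance between $(B(n),\rho/n)$ and the unit ball of $(G,d)$ is at most $Cn^{-\alpha}$ for all $n\geq1$.
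\end{thm}

It is enough to know this for torsion-free groups. Indeed, the torsion subgroup is finite and normal, so dividing by it changes word distances by a bounded amount.

\end{document}
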